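\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\numberwithin{equation}{section}

\def\L{{\mathbb L}}
\def\F{{\mathbb F}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Poincar\'e inequalities and finite rank approximation]
{Higher order Poincar\'e inequalities and finite rank approximation in $\L^p$.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Under a Poincar\'e inequality, a symmetric Markov semi-group converges exponentially fast to a
rank one operator in every $\L^p$, $1<p<+\infty$. We show that when $n$ slow modes are allowed,
the corresponding statement for $p\neq 2$ may require rank $\exp(n^c)$. The obstruction lies in
$\L^p$ itself. This space has $n$-dimensional subspaces which cannot be fixed by an operator of
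bounded norm and rank less than $\exp(n^{c_p})$. Hence the function governing the uniform
approximation property of $\L^p$, whose growth was left open by Bourgain, is exponential in a
power of $n$.
\end{abstract}

\maketitle

\section{Introduction and main results.}

Consider a Markov semi-group $P_t=e^{tL}$ which is symmetric with respect to a probability measure
$\mu$, and denote by $\mathcal E$ its Dirichlet form. We always take $1<p<+\infty$, and we write
$p'$ for the conjugate exponent and $\|\cdot\|_p$ for the norm of $\L^p(\mu)$. Given integers
$n,k\geq 1$, we want to compare two properties.
\begin{itemize}
\item[] (\textbf{H-Poinc})$_n$. \quad There is a subspace $F\subset\L^2(\mu)$ of dimension at most
$n$ such that, for all $f$ orthogonal to $F$,
$$\int f^2\,d\mu\,\leq\, C_P\,\mathcal E(f,f)\,.$$
\item[] (\textbf{H-p})$_k$. \quad There is an operator $R$ on $\L^p(\mu)$ of rank at most $k$ such
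that, for all $f$ and all $t\geq 0$,
$$\|P_t(f-Rf)\|_p\,\leq\, K_p\,e^{-\lambda_p t}\,\|f\|_p\,.$$
\end{itemize}
By the spectral theorem, (\textbf{H-Poinc})$_n$ gives (\textbf{H-2})$_n$ with $K_2=1$ and
$\lambda_2=1/C_P$.

For $n=1$ the first property is the usual Poincar\'e inequality. Answering a question of Ledoux
and Naor, Cattiaux, Guillin and Roberto \cite{CGR} proved for diffusions that it is equivalent to
(\textbf{H-p})$_1$ with $Rf=\int f\,d\mu$. In their result $K_p$ and $\lambda_pC_P$ depend on $p$
only. General symmetric semi-groups are treated in \cite{HMO}.

For $n>1$ the spectral projection onto the slow modes may have a large norm on $\L^p$, and simple
interpolation no longer gives constants independent of $n$. The heat smoothing problem of Mendel
and Naor \cite{MN}, see also \cite{HMO,EI}, asks for the $\L^p$ decay on the kernel of this
projection in the case of the discrete cube. In (\textbf{H-p})$_k$ one is free to replace the
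spectral projection by any other operator, and the question is how large its rank has to be. We
answer it for random walks on the groups $\F_2^N$.

\smallskip

Let $V$ be a finite dimensional vector space over $\F_2$. We give its dual $V^*$ the uniform
probability measure. The characters of $V^*$ are the Walsh functions
$\chi_\xi(x)=(-1)^{\<\xi,x\>}$, $\xi\in V$. The random walk with jump rates $\nu\geq 0$ has
generator $Lf(x)=\sum_h\nu(h)(f(x+h)-f(x))$. It is symmetric, and
\begin{equation}\label{eqpsi}
L\chi_\xi=-\psi(\xi)\,\chi_\xi\,,\qquad \psi(\xi)=2\,\nu\{h\,:\,\<\xi,h\>=1\}\,.
\end{equation}
So (\textbf{H-Poinc})$_n$ means that $\psi(\xi)<1/C_P$ for at most $n$ frequencies $\xi$.

\begin{theorem}\label{thmsemi}
Let $p\neq 2$.
\begin{enumerate}
\item[(1)] If a random walk on $\F_2^N$ satisfies (\textbf{H-Poinc})$_n$, then it satisfies
(\textbf{H-p})$_{2^n}$ with $K_p=2$ and $\lambda_p=2/(\max(p,p')\,C_P)$.
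\item[(2)] For all $K\geq 1$ and $\lambda>0$ there is $c=c(p,K,\lambda)>0$ with the following
property. For every large $n$ one can find an irreducible random walk on some $\F_2^N$ which
satisfies (\textbf{H-Poinc})$_n$ with $C_P=1$, and for which (\textbf{H-p})$_k$ with $K_p=K$ and
$\lambda_p=\lambda$ forces
$$k\,\geq\,\exp(n^c)\,.$$
\end{enumerate}
\end{theorem}

Statement (1) is elementary. For a subspace $H\subset V$, the orthogonal projection $Q_H$ onto the
span of $\{\chi_\xi,\ \xi\in H\}$ is an average of translations, hence a contraction of every
$\L^r$. Let $H$ be spanned by the frequencies with $\psi<1/C_P$, so that $|H|\leq 2^n$. The norm of
$P_t(I-Q_H)$ is at most $e^{-t/C_P}$ on $\L^2$, and at most $2$ on $\L^1$ and $\L^\infty$. The
Riesz--Thorin theorem gives (1).

\medskip

Statement (2) leads to an old problem about $\L^p$ spaces. In (\textbf{H-p})$_k$, the value $t=0$
bounds the norm of $R$, while the limit $t\to+\infty$ shows that the adjoint of $R$ fixes all
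sufficiently slow eigenfunctions. Define $k_p(n,K)$ as the least $k$ such that, for every subspace
$E\subset\L^p[0,1]$ of dimension at most $n$, some operator $T$ on $\L^p[0,1]$ satisfies
$$Tf=f\ \hbox{ for all } f\in E\,,\qquad \|T\|\leq K\,,\qquad \rank T\leq k\,.$$
Pe{\l}czy\'nski and Rosenthal \cite{PR} proved that $k_p(n,K)$ is finite for $K>1$. This is the
uniform approximation property of $\L^p$. Obviously $k_2(n,K)=n$, and Johnson and Pisier \cite{JP}
showed that linear growth of the analogous function characterizes weak Hilbert spaces. For $\L^1$
and $\L^\infty$ the growth is exponential \cite{FJS}. In the remaining cases Bourgain \cite{Bo}
proved that $k_p(n,K)$ has an exponential upper bound and no polynomial one. He left its actual
behaviour open, even for translation invariant subspaces; see also the survey \cite{JS}. We know of
no later improvement of his lower bound. Our main result is the following.

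\begin{theorem}\label{thmuap}
For every $p\neq 2$ there is $c_p>0$ such that, for all large $n$ and all $1\leq K\leq c_p\log n$,
$$k_p(n,K)\,\geq\,\exp(n^{c_p})\,.$$
This is witnessed by a subspace spanned by Walsh functions.
\end{theorem}

Together with the known upper bound, this shows that $\log\log k_p(n,K)$ is of order $\log n$ for
every fixed $p\neq 2$ and $K>1$.

\medskip

Both theorems come from one statement on Fourier multipliers. For $\sigma:V\to\C$, let $M_\sigma$
be the operator defined by $M_\sigma\chi_\xi=\sigma(\xi)\chi_\xi$. For $X\subset V$, we denote by
$\sigma[X]$ the mean value of $\sigma$ on $X$. A set $\mathcal S$ of functions on $V$ is called
\emph{$K$-bounded} if
\begin{equation}\label{eqbounded}
\Big\|\Big(\sum_i|M_{\sigma_i}f_i|^2\Big)^{1/2}\Big\|_p\,\leq\,
K\,\Big\|\Big(\sum_i|f_i|^2\Big)^{1/2}\Big\|_p
\end{equation}
for all finite sequences $\sigma_i\in\mathcal S$ (repetitions are allowed) and all $f_i:V^*\to\C$.
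Since $M_\sigma$ is its own transpose, this notion is the same for $p$ and for $p'$.

\begin{theorem}\label{thmmult}
For every $p\neq 2$ there are constants $A_p$ and $b_p$ with the following property. Let
$D\geq b\geq b_p$ be integers and let $V=\F_2^D$. There is a family $(X_\omega)_{\omega\in\Omega}$
of subspaces of $V$, with
$$|\Omega|\leq D^{A_p}\qquad\hbox{and}\qquad\dim X_\omega\leq b\,,$$
such that every $K$-bounded family $(\sigma_\omega)_{\omega\in\Omega}$ satisfies
$$\Big|\frac1{|\Omega|}\sum_{\omega\in\Omega}
\big(\sigma_\omega[X_\omega]-\sigma_\omega[V]\big)\Big|\,\leq\,\frac{2K}{b}\,.$$
\end{theorem}

In particular, the mean of a bounded multiplier over all $2^D$ frequencies is almost determined by
its values at $D^{O(1)}$ of them.

The proof has three steps. We first show that a random subspace can be enlarged, with little change
in the mean of the multiplier, when it contains the image of a well spread random hyperplane. By
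repeating this, we connect $V$ to polynomially many subspaces of dimension about $D^\gamma$, where
$\gamma<1$. Finally we start again inside each of these subspaces.

Several ingredients are borrowed. Comparing normalized traces along a chain of spaces is the method
of Enflo \cite{En}, and the reduction of the present problem to multipliers on the Cantor group is
already in \cite{Bo}. Testing different translates of a multiplier simultaneously is the idea of
Y.~Meyer's lemma in \cite{Fe}. The second step uses Frobenius twists as in Steinberg's tensor
product theorem \cite{St}. The third one is modelled on the composition of probabilistically
checkable proofs \cite{AS}. None of these results is needed in the proofs below.

\section{Multipliers and random hyperplanes.}\label{secmult}

We work with complex scalars. The real case follows, because complexification changes neither the
rank nor the norm of an operator on $\L^p$. We begin with some standard facts.

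\begin{lemma}\label{lemstandard}
\begin{enumerate}
\item[(a)] Let $\mathcal S$ be $K$-bounded on $V$, and let $A:U\to V$ be $\F_2$-linear. Then the
functions $u\mapsto\sigma(\xi+Au)$, where $\sigma\in\mathcal S$ and $\xi\in V$, form a $K$-bounded
set on $U$.
\item[(b)] Let $T$ be an operator on $\L^p(V^*)$ with $\|T\|\leq K$, and put
$\sigma_T(\xi)=\int(T\chi_\xi)\,\chi_\xi\,d\mu$. Then $\{\sigma_T\}$ is $K$-bounded, and for every
subspace $H\subset V$,
$$\rank T\,\geq\,|H|\,\big|\sigma_T[H]\big|\,/K\,.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\tau_i(u)=\sigma_i(\xi_i+Au)$ and $f_i:U^*\to\C$. For $y\in U^*$ define
$F_i(x)=\chi_{\xi_i}(x)f_i(y+A^*x)$ on $V^*$. Expanding $f_i$ in characters gives
$$M_{\sigma_i}F_i(x)=\chi_{\xi_i}(x)\,(M_{\tau_i}f_i)(y+A^*x)\,.$$
Apply \eqref{eqbounded} to the $F_i$, take $p$-th powers and average over $y$.

(b) The operator $M_{\sigma_T}$ is the average of the conjugates of $T$ by translations, so its
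norm is at most $K$. Apply it to $\sum_i g_if_i$, where the $g_i$ are independent standard complex
Gaussian variables, and take $p$-th moments. This classical argument of Marcinkiewicz and Zygmund
gives \eqref{eqbounded}. Finally, $|H|\,\sigma_T[H]$ is the trace of $Q_HT$. This operator has at
most $\rank T$ non-zero eigenvalues, counted with multiplicity, and their moduli are at most $K$.
\end{proof}

In proving Theorem \ref{thmmult} we may assume that $p>2$. Let $m$ be the least power of $2$ such
that
\begin{equation}\label{eqm}
m\,\Big(\frac12-\frac1p\Big)\,\geq\,2\,.
\end{equation}
For a power $q$ of $2$ we put $U=\F_q^m$. A \emph{hyperplane} will be an $\F_q$-subspace of $U$ of
codimension one. For Fourier analysis we regard $U$ as a vector space over $\F_2$. The next lemma
is the only place in this section where $p\neq2$ is used.

\begin{lemma}\label{lemmove}
Let $\mathcal S$ be $K$-bounded on $V$, let $Z$ be a finite $\F_2$-vector space, and let
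$\beta:U\times Z\to V$ be $\F_2$-bilinear. On a finite probability space, consider a random
$\sigma\in\mathcal S$, a random hyperplane $W$ and random subspaces $X,X'\subset V$, with any joint
law. Assume that
\begin{enumerate}
\item[(i)] no value of $W$ has probability larger than $q^{2-m}$,
\item[(ii)] $X+\beta(u,Z)$ equals $X$ for every $u\in W$, and equals $X'$ for every $u\notin W$.
\end{enumerate}
Then
$$\big|\,\E\big(\sigma[X]-\sigma[X']\big)\big|\,\leq\,\frac K{q-1}\,.$$
\end{lemma}

\begin{proof}
Given the other variables, choose $\xi$ uniformly in $X$. Fix $z\in Z$ for the moment, and set
$$\tau(u)=\sigma(\xi+\beta(u,z))\,,\qquad
\kappa(y)=\frac1{|U|}\sum_{u\in U}\tau(u)\,\chi_u(y)\quad(y\in U^*)\,.$$
Thus $\kappa=M_\tau\mathbf 1_{\{0\}}$. By Lemma \ref{lemstandard}(a), the possible values of $\tau$
form a $K$-bounded set. Apply \eqref{eqbounded} with exponent $p'$, letting $i$ run over the
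probability space and taking $f_i=\sqrt{\P(i)}\,\mathbf 1_{\{0\}}$. We obtain
$\sum_y(\E|\kappa(y)|^2)^{p'/2}\leq K^{p'}$. By H\"older's inequality,
\begin{equation}\label{eqkernel}
\sum_{y\in U^*}\big(\E|\kappa(y)|^2\big)^{1/2}\,\leq\,K\,q^{m/p}\,.
\end{equation}

Let $W^\perp\subset U^*$ be the annihilator of $W$. We have $\tau[U]=\kappa(0)$ and
$\tau[W]=\sum_{y\in W^\perp}\kappa(y)$. The sum of two distinct hyperplanes is $U$, so a given
$y\neq0$ annihilates at most one hyperplane. By (i), $\P(y\in W^\perp)\leq q^{2-m}$. The
Cauchy--Schwarz inequality, \eqref{eqkernel} and \eqref{eqm} now give
$$\E\big|\tau[W]-\tau[U]\big|\,\leq\,\sum_{y\neq0}\E\big(\mathbf 1_{y\in W^\perp}|\kappa(y)|\big)
\,\leq\,K\,q^{1-\frac m2+\frac mp}\,\leq\,\frac Kq\,.$$

Now take $z$ uniform in $Z$ and independent of everything else. Given $(\sigma,W,X,X')$, the vector
$\xi+\beta(u,z)$ is uniform on the subspace $X+\beta(u,Z)$. By (ii), the conditional expectation of
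$\tau[W]$ is $\sigma[X]$, and that of $\tau[U]$ is $\frac1q\,\sigma[X]+(1-\frac1q)\,\sigma[X']$.
Hence $(1-\frac1q)\,|\E(\sigma[X]-\sigma[X'])|\leq K/q$.
\end{proof}

We shall apply this lemma to the factors of a tensor power of $U$, one after the other. Taking an
independent hyperplane in each factor would produce too many subspaces. Frobenius twists allow us
to use a single hyperplane for all the factors.

\begin{lemma}\label{lemstep}
Let $r\geq1$, $q=m^{2r}$ and $\Gamma_r=GL_m(\F_q)$. Every $\F_2$-vector space $V$ of dimension at
most $m^r$ has subspaces $(X_g)_{g\in\Gamma_r}$, with
$$\dim X_g\,\leq\,2r\,(m-1)^r\log_2m\,,$$
such that, for every $K$-bounded family $(\sigma_g)$ and for $g$ uniform in $\Gamma_r$,
$$\big|\,\E\big(\sigma_g[X_g]-\sigma_g[V]\big)\big|\,\leq\,K\,m^{-r}\,.$$
\end{lemma}

\begin{proof}
All tensor products are over $\F_q$. There is an $\F_2$-linear map $A$ from $U^{\otimes r}$ onto
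$V$, and $(\sigma\circ A)[X]=\sigma[AX]$ for every subspace $X$. By Lemma \ref{lemstandard}(a), it
is therefore enough to treat $V=U^{\otimes r}$.

Let $\varphi$ square each entry of a vector or of a matrix over $\F_q$. On $U$ this map is an
additive bijection which sends hyperplanes to hyperplanes. Put $W_0=\F_q^{m-1}\times\{0\}$ and
$W=gW_0$. For $0\leq i\leq r$ define the random subspace
$$Y_i=W\otimes\varphi W\otimes\cdots\otimes\varphi^{i-1}W\otimes U^{\otimes(r-i)}\,.$$
Then $Y_0=V$. We take $X_g=Y_r$, whose dimension over $\F_2$ is $(m-1)^r\log_2q$, as required. We
claim that for $0\leq i<r$,
\begin{equation}\label{eqonefactor}
\big|\,\E\big(\sigma_g[Y_{i+1}]-\sigma_g[Y_i]\big)\big|\,\leq\,(m-1)^i\,\frac K{q-1}\,.
\end{equation}
The lemma follows by summation, since $\sum_{i<r}(m-1)^i\leq m^{r-1}$ and
$m^{r-1}/(q-1)\leq m^{-r}$.

\smallskip

To prove \eqref{eqonefactor}, define for $s\in U$
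$$\pi(s)=s\otimes\varphi s\otimes\cdots\otimes\varphi^{i-1}s\,,$$
with $\pi(s)=1$ when $i=0$. For $c\in W_0$, the coordinates of $\pi(c)$ in $W_0^{\otimes i}$ are the
monomials
$$c_{a_0}\,c_{a_1}^{2}\,c_{a_2}^4\cdots c_{a_{i-1}}^{2^{i-1}}\,,\qquad
1\leq a_0,\dots,a_{i-1}\leq m-1\,.$$
They are distinct, by uniqueness of binary expansions, and their degree in each variable is less
than $2^i\leq q$. So they are linearly independent functions on $W_0$, which means that the vectors
$\pi(c)$ span $W_0^{\otimes i}$. Put $B=(m-1)^i$, and fix non-zero vectors
$c^{(1)},\dots,c^{(B)}\in W_0$ whose images under $\pi$ form a basis of $W_0^{\otimes i}$. Let
$s_j=gc^{(j)}$. Since
$$\pi(s_j)=\big(g\otimes\varphi g\otimes\cdots\otimes\varphi^{i-1}g\big)\,\pi(c^{(j)})\,,$$
the vectors $\pi(s_j)$ form a basis of $W\otimes\cdots\otimes\varphi^{i-1}W$. Consequently the
subspaces
$$X^{(j)}=Y_{i+1}+\sum_{l\leq j}\pi(s_l)\otimes U^{\otimes(r-i)}\,,\qquad 0\leq j\leq B\,,$$
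increase from $X^{(0)}=Y_{i+1}$ to $X^{(B)}=Y_i$.

Fix $1\leq j\leq B$, and condition on the value $s$ of the single vector $s_j$. The map
$$\beta(u,z)=\pi(s)\otimes\varphi^iu\otimes z\,,\qquad u\in U,\quad z\in Z=U^{\otimes(r-i-1)}\,,$$
is then deterministic, and it is $\F_2$-bilinear. We check the assumptions of Lemma \ref{lemmove}
for $\sigma=\sigma_g$, $X=X^{(j-1)}$ and $X'=X^{(j)}$.

The group $\Gamma_r$ acts transitively on the pairs made of a non-zero vector and a hyperplane
containing it. So, conditionally, $W$ is uniform among the hyperplanes containing $s$. There are
$(q^{m-1}-1)/(q-1)\geq q^{m-2}$ of them, which gives (i).

Since $s\in W$, the subspace $\pi(s)\otimes\varphi^iW\otimes Z$ lies in $Y_{i+1}$, hence in $X$.
Thus $\beta(u,Z)\subset X$ for $u\in W$. If $u\notin W$, then $\varphi^iW+\F_q\,\varphi^iu=U$, and
so $X+\beta(u,Z)=X+\pi(s)\otimes U\otimes Z=X'$. This is (ii).

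Applying Lemma \ref{lemmove} and then averaging over $s$, we get
$$\big|\,\E\big(\sigma_g[X^{(j-1)}]-\sigma_g[X^{(j)}]\big)\big|\,\leq\,\frac K{q-1}\,.$$
Summing over $j$ gives \eqref{eqonefactor}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thmmult}}]
Put $\gamma=1-1/(2m\log m)$. Then $m-1<m^\gamma$, so there is an integer $r_*\geq 1$ such that
\begin{equation}\label{eqdrop}
2r\,(m-1)^r\log_2m\,\leq\,m^{\lfloor\gamma r\rfloor}\qquad\hbox{for all } r\geq r_*\,.
\end{equation}
Let $b_p=m^{r_*}$. Let $r_0$ be the least integer with $m^{r_0}\geq D$, put
$r_{i+1}=\lfloor\gamma r_i\rfloor$, and let $j$ be the first index with $m^{r_j}\leq b$. The
integers $r_0,\dots,r_{j-1}$ are distinct and larger than $r_*$.

We take $\Omega=\Gamma_{r_0}\times\cdots\times\Gamma_{r_{j-1}}$. To each
$\omega=(g_0,\dots,g_{j-1})$ we attach subspaces $V=V_0\supset V_1\supset\cdots\supset V_j$, where
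$V_i$ depends only on $g_0,\dots,g_{i-1}$ and has dimension at most $m^{r_i}$. Namely, we apply
Lemma \ref{lemstep} to $V_i$ with $r=r_i$, and we let $V_{i+1}$ be the subspace of index $g_i$. The
bound on its dimension is \eqref{eqdrop}. Set $X_\omega=V_j$, so that $\dim X_\omega\leq b$. As
$m^{r_0}\leq mD\leq D^2$, we have
$$|\Omega|\,\leq\,m^{2m^2\sum_i r_i}\,\leq\,(m^{r_0})^{2m^2/(1-\gamma)}\,\leq\,D^{A_p}\,,
\qquad A_p=8m^3\log m\,.$$

Let $\omega$ be uniform in $\Omega$, and condition on all its coordinates except $g_i$. This fixes
$V_i$, and the restrictions of the $\sigma_\omega$ to $V_i$ are $K$-bounded. Lemma \ref{lemstep}
yields $|\E(\sigma_\omega[V_{i+1}]-\sigma_\omega[V_i])|\leq Km^{-r_i}$. The numbers $m^{-r_i}$,
$i<j$, are distinct powers of $m$ smaller than $1/b$, so their sum is at most $2/b$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thmuap}}]
For large $n$, apply Theorem \ref{thmmult} with $D=\lfloor n^{1/(A_p+1)}\rfloor$ and
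$b=\lfloor\log_2D\rfloor$. Let $E\subset\L^p(V^*)$ be spanned by the $\chi_\xi$ with
$\xi\in\bigcup_\omega X_\omega$. Then $\dim E\leq2^bD^{A_p}\leq n$.

Identify $\L^p(V^*)$ with the functions on $[0,1]$ which depend on the first $D$ binary digits.
Suppose that an operator on $\L^p[0,1]$ fixes $E$ and has norm at most $b/4$. Restrict it to
$\L^p(V^*)$ and compose it with the conditional expectation onto this space. The resulting operator
$T$ still fixes $E$, and neither the norm nor the rank has increased.

We have $\sigma_T=1$ on every $X_\omega$. Theorem \ref{thmmult}, used with
$\sigma_\omega=\sigma_T$, gives $|1-\sigma_T[V]|\leq1/2$. By Lemma \ref{lemstandard}(b),
$$\rank T\,\geq\,2^{D+1}/b\,.$$
This proves the theorem with $c_p=1/(4A_p+4)$.
\end{proof}

\section{Proof of Theorem \ref{thmsemi}.}

Only statement (2) is left. We cannot just declare the frequencies in $\bigcup_\omega X_\omega$ to
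be the slow ones. Indeed $P_t$ is itself a bounded multiplier, so Theorem \ref{thmmult} would make
most of $V$ slow. Instead we write the generators of each $X_\omega$ as sums of many new
frequencies, and only these are made slow.

The next lemma passes from short sums to long ones. It is a non-existence statement for multipliers
of the kind used in \cite{Bo}, and a discrete relative of the holomorphy of Ornstein--Uhlenbeck
multipliers \cite{HMM}. We claim no novelty for it. We write $|\xi|$ for the Hamming weight.

\begin{lemma}\label{lemvitali}
Let $p\neq2$, $K\geq1$ and $0<\eta<1/2$. The following holds for all large enough $M$. If
$\sigma:\F_2^M\to\C$ satisfies $\|M_\sigma\|_{p\to p}\leq K$, and $\sigma(\xi)=1$ whenever
$|\xi|\leq\eta M$, then $|\sigma[\F_2^M]-1|\leq1/4$.
\end{lemma}

\begin{proof}
By duality we may take $p>2$. Write $M_\sigma f=\sum_y\kappa(y)f(\cdot+y)$, so that
$\sigma(\xi)=\sum_y\kappa(y)\chi_\xi(y)$, and consider the polynomial
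$\Phi(w)=\sum_y\kappa(y)\,w^{|y|}$.

For $z\in\C\setminus\{0\}$, put $f(x)=z^{|x|}$ and $g(x)=(|z|^{p-2}\bar z)^{|x|}$. A computation in
each coordinate shows that
$$\int(M_\sigma f)\,g\,d\mu=\Phi(w)\,\|f\|_p\,\|g\|_{p'}\,,\qquad
w=\frac{z+|z|^{p-2}\bar z}{1+|z|^p}\,.$$
When $z$ describes the circle of radius $\rho<1$, the point $w$ describes an ellipse centred at
$0$, with semi-axes $(\rho\pm\rho^{p-1})/(1+\rho^p)$. It is non-degenerate because $p>2$. By the
maximum principle, $|\Phi|\leq K$ inside it. Choose $\rho$ so close to $1$ that the real semi-axis
$a$ lies in $(1-2\eta,1)$.

For $0\leq w\leq1$ we have $\Phi(w)=\E\,\sigma(\xi)$, where the coordinates of $\xi$ are independent
Bernoulli variables of mean $(1-w)/2$. Since $|\sigma|\leq K$,
$$|\Phi(w)-1|\,\leq\,(K+1)\,\P(|\xi|>\eta M)\,.$$
For $1-2\eta<w<a$ the right hand side tends to $0$ as $M\to+\infty$. So, along any sequence of
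admissible multipliers with $M\to+\infty$, Vitali's theorem shows that $\Phi\to1$ everywhere inside
the ellipse. In particular $\sigma[\F_2^M]=\Phi(0)\to1$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thmsemi}(2)}]
Put $K'=K+1$. Fix an integer $b\geq\max(b_p,8K')$ and let $\eta=\min(\lambda,1)/(4b)$. Then fix
$J\geq2$ so large that Lemma \ref{lemvitali} applies to $K'$, $\eta$ and $M=bJ$. These choices
depend only on $p$, $K$ and $\lambda$.

Let $D\geq4bJ$, and take $V=\F_2^D$ and $(X_\omega)_{\omega\in\Omega}$ from Theorem \ref{thmmult}.
Put $\mathcal I=\Omega\times\{1,\dots,b\}$. Choose vectors $(v_i)_{i\in\mathcal I}$ such that
$v_{(\omega,1)},\dots,v_{(\omega,b)}$ span $X_\omega$ for each $\omega$.

\smallskip
\noindent\emph{The walk.} The state space is the $\F_2$-vector space
$$G=\Big\{(x,y)\in V^*\times\F_2^{\,\mathcal I\times\{1,\dots,J\}}\ :\
\sum_{a=1}^Jy_{i,a}=\<v_i,x\>\ \hbox{ for all } i\in\mathcal I\Big\}\,.$$
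It projects onto $V^*$, so $V$ is a subspace of the frequency space $G^*$. If $e_{i,a}\in G^*$
denotes the coordinate $y_{i,a}$, then $\sum_ae_{i,a}=v_i$. Every $\xi\in G^*$ can be written as
\begin{equation}\label{eqrep}
\xi=v+\sum_{i\in\mathcal I}\ \sum_{a\in S_i}e_{i,a}\,,\qquad v\in V,\quad S_i\subset\{1,\dots,J\}\,.
\end{equation}
Replacing $S_i$ by its complement and $v$ by $v+v_i$ does not change $\xi$. So we can always
arrange that $|S_i|\leq J/2$ for all $i$.

The walk has two kinds of jumps.
\begin{itemize}
\item At rate $1$, choose independently a uniform $x\in V^*$ and uniform indices
$a_i\in\{1,\dots,J\}$, $i\in\mathcal I$. Add the element $(x,y)\in G$ for which
$y_{i,a_i}=\<v_i,x\>$ and all other coordinates of $y$ vanish.
\item For each $i$ and each pair $a<a'$, flip both $y_{i,a}$ and $y_{i,a'}$ at rate $J^{-2}$.
\end{itemize}
By \eqref{eqpsi}, for any representation \eqref{eqrep},
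\begin{equation}\label{eqeigen}
\psi(\xi)=\P\Big(v+\sum_{i\,:\,a_i\in S_i}v_i\neq0\Big)
+\frac2{J^2}\sum_{i\in\mathcal I}|S_i|\,(J-|S_i|)\,.
\end{equation}

\smallskip
\noindent\emph{The spectrum.} Take a representation with all $|S_i|\leq J/2$. The second term of
\eqref{eqeigen} is then at least $\sum_i|S_i|/J$. The first term equals $1$ unless $v$ belongs to
the span of $\{v_i\,:\,S_i\neq\emptyset\}$. In particular $\psi(\xi)\geq1/J$ for $\xi\neq0$, and the
walk is irreducible. Moreover, if $\psi(\xi)<1$ then $\sum_i|S_i|<J$, and once the $S_i$ are given
there are at most $2^J$ choices for $v$. The number of such $\xi$ is therefore at most
$$2^J\,(1+|\mathcal I|J)^J\,\leq\,(4bJD^{A_p})^J\,\leq\,D^{A}\,,\qquad A=(A_p+1)J\,.$$
For large $n$ we take $D=\lfloor n^{1/A}\rfloor$. Then (\textbf{H-Poinc})$_n$ holds with $C_P=1$.

\smallskip
\noindent\emph{The rank.} Assume that $\|P_t(f-Rf)\|_p\leq Ke^{-\lambda t}\|f\|_p$ for all $f$ and
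$t$. Taking $t=0$ gives $\|R\|\leq K'$. Let $\sigma=\sigma_R$ be as in Lemma
\ref{lemstandard}(b). We have
$$e^{-t\psi(\xi)}\,|1-\sigma(\xi)|=\Big|\int P_t(\chi_\xi-R\chi_\xi)\,\chi_\xi\,d\mu\Big|
\,\leq\,Ke^{-\lambda t}\,,$$
so $\sigma(\xi)=1$ whenever $\psi(\xi)<\lambda$.

Fix $\omega$. Let $H_\omega$ be the span of the $M=bJ$ vectors $e_{i,a}$ with
$i\in\{\omega\}\times\{1,\dots,b\}$, and note that $X_\omega\subset H_\omega$. If $\xi$ is a sum of
$s\leq\eta M$ of these vectors, then \eqref{eqeigen} with $v=0$ gives $\psi(\xi)\leq3s/J<\lambda$,
and hence $\sigma(\xi)=1$. By Lemma \ref{lemstandard}(a), we may apply Lemma \ref{lemvitali} to the
composition of $\sigma$ with the natural map from $\F_2^M$ onto $H_\omega$. We obtain
\begin{equation}\label{eqlocal}
\big|\sigma[H_\omega]-1\big|\,\leq\,1/4\qquad\hbox{for all }\omega\in\Omega\,.
\end{equation}

For any choice of $\xi_\omega\in H_\omega$, the functions $\sigma_\omega(v)=\sigma(\xi_\omega+v)$
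form a $K'$-bounded family on $V$. Apply Theorem \ref{thmmult} to this family, and average over
uniformly chosen $\xi_\omega$. Since $X_\omega\subset H_\omega$, the result is
$$\Big|\frac1{|\Omega|}\sum_{\omega\in\Omega}\big(\sigma[H_\omega]-\sigma[H_\omega+V]\big)\Big|
\,\leq\,\frac{2K'}b\,\leq\,\frac14\,.$$
In view of \eqref{eqlocal}, some $\omega$ satisfies $|\sigma[H_\omega+V]|\geq1/2$. Lemma
\ref{lemstandard}(b) now gives $\rank R\geq2^D/(2K')$. For large $n$ this exceeds $\exp(n^c)$, with
$c=1/(2A)$.
\end{proof}

\section{Final remarks.}

\textbf{The exponent.}
We have determined the order of $\log\log k_p(n,K)$, but not that of $\log k_p(n,K)$. With
$\theta=|\frac12-\frac1p|$, the proof gives an exponent $c_p$ of order $\theta^3/\log(1/\theta)$,
which we did not try to optimize. We do not know whether $\log k_p(n,K)=n^{1-o(1)}$ for fixed
$p\neq2$ and $K>1$.

\medskip

\textbf{Other spaces.}
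The subspace in Theorem \ref{thmuap} lies in a finite dimensional $\ell_p^N$, and the ambient space
was used only through a bounded projection onto this $\ell_p^N$. So, for fixed $K$, the same lower
bound holds in every Banach space containing uniformly isomorphic and uniformly complemented copies
of the spaces $\ell_p^N$, for some $1<p<+\infty$, $p\neq2$. Since a projection fixes its range,
the theorem also gives an $n$-dimensional subspace of $\L^p$ which is not contained in any
$K$-complemented subspace of dimension less than $\exp(n^{c_p})$.

\medskip

\textbf{The semi-groups.}
The walks of Theorem \ref{thmsemi}(2) satisfy the usual Poincar\'e inequality with the constant
$J$, which does not depend on $n$. They thus converge to the mean in $\L^p$ at a rate independent
of $n$. The huge rank is the price of raising this rate to $\lambda$ while keeping $K_p$ bounded.
These examples are jump processes, and we have not written down a diffusion version. Finally, the
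bound on $\|R\|$ is essential in our argument. Theorem \ref{thmsemi} therefore does not decide the
question of \cite{MN}, which concerns the decay on a subspace and involves no projection.

\end{document}
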